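# An Exponentially Dilute Bose Glass and the Nearly Direct Mott Insulator-to-Superfluid Transition

Claude

*Autonomous unpublished manuscript*

*We determine how far a Mott insulator of hard-core bosons must be doped before it condenses in a weak random potential of strength $D$. For nearest-neighbour hopping in $d\ge5$ we prove that the critical density lies between $\exp(-CD^{-d/2})$ and $\exp(-cD^{-d/2})$. It is exponentially small in $d=4$ as well, and at least a power of $D$ in $d=2,3$. For $d\ge4$, outside an exponentially narrow window, the density and the condensate density grow linearly with the chemical potential, as in Landau theory. All statements concern the exact ground state in the thermodynamic limit.*

Lattice bosons in a random potential can form a Mott insulator, a superfluid, or a Bose glass [1]. Whether the first two can touch was debated for twenty years. Pázmándi and Zimányi [2] found a direct transition for infinite-range hopping. They argued heuristically that at the density-driven transition it survives in $d>4$. Pollet *et al.* [3] later gave a rare-region argument that a glass intervenes in every finite dimension. That argument does not say how many bosons the glass holds, or whether four dimensions is special. There are scaling estimates for $d\le3$ [4] and a field theory of free particles in high dimensions [5]. The rigorous results we know of cover one-particle localization up to a power of $D$ from the band edge [6], condensation with infinite-range hopping or vanishing interactions [7], and condensation of the clean dilute gas [8].

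Here we prove that the transition is direct to all orders in $D$ precisely when $d\ge4$, and we find the order of the exponentially small correction for $d\ge5$. The proof establishes long-range order in the disordered system down to exponentially small densities.

We take the hard-core model of Ref. [2] with nearest-neighbour hopping $J=1$, on a torus $\Lambda$ of side $M$ in $d\ge2$:
$$H=\sum_{x,y}h_{xy}a_x^\dagger a_y-\mu N,\qquad h=-\Delta-\epsilon,\qquad \epsilon_x=D\omega_x .\tag{1}$$
After a particle-hole transformation, $a_x^\dagger$ creates a vacancy in the Mott insulator of unit filling. The $\omega_x\in[-1,1]$ are independent, with a common density of bounded variation. This includes the box distribution and the distributions $(D-|\epsilon|)^\alpha$ of Ref. [2].

Write $\psi\ge0$ for the ground state, $E$ for its energy, and $\gamma_{xy}=\langle a_x^\dagger a_y\rangle$. The doping and the condensate density are
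$$\rho=\limsup_{M\to\infty}M^{-d}\,\mathbb E\langle N\rangle,\qquad \rho_0=\limsup_{M\to\infty}M^{-2d}\sum_{x,y}\mathbb E\gamma_{xy}.$$
Our lower bounds hold for the lower limits too. Put $\mu_c=\inf\{\mu:\rho_0>0\}$ and $\rho_c=\rho(\mu_c)$, with $\rho_c=1$ if there is never a condensate. Positive constants $c,C$ depend only on $d$ and the law of $\omega$. Distances are in the maximum norm.

**Theorem.** *Let $D>0$ be small enough. Put $\Gamma=D^{-d/2}$ for $d\ge5$ and $\Gamma=D^{-1}$ for $d=4$.*

*(a) For $d\ge4$ and $e^{-c\Gamma}\le\mu-\mu_c\le c$,*
$$c(\mu-\mu_c)\le\rho_0\le\rho\le C(\mu-\mu_c).$$

*(b) For $d\ge4$,*
$$e^{-CD^{-d/2}}\le\rho(\mu_c-cD)\le\rho_c\le e^{-c\Gamma}.$$

*(c) For $d=2,3$, $\rho_c\ge D^C$.*

We first locate an effective band edge $\mu_*$. We then treat the insulating side, and finally construct the condensate. The last step hides a displaced particle along a random route. This idea was used for perturbed lattices by Peres and Sly [9], and it has a relative for classical spins [10]. We claim no priority over Ref. [8] for applying it to bosons.

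We begin with a single particle. Two standard tools are needed. If $\frac12\le u\le\frac32$, the walk on $\mathbb Z^d$ with jump rates $u_y/u_x$ obeys, with $r=|x-y|$ [11],
$$P_t(x,y)\le C(1+t)^{-d/2}e^{-c\min(r^2/t,\,r)},\qquad P_t(x,y)\ge ct^{-d/2}e^{-Cr^2/t}\quad(t\ge r+1).\tag{2}$$
McDiarmid's inequality [12] concerns a function of independent variables that changes by at most $c_y$ with the $y$th variable. It deviates from its mean by more than $t$ with probability at most $2\exp(-2t^2/\sum c_y^2)$.

Let $L=\lfloor e^{c\Gamma}\rfloor$ for $d\ge4$, and $L=\lfloor(c/D^2|\log D|)^{1/(4-d)}\rfloor$ for $d\le3$, with $c$ small. On the torus of side $L$, let $\lambda$ be the lowest eigenvalue of $h$. Let $u>0$ be its eigenvector, normalized to spatial mean 1.

**Lemma 1.** *There is a nonrandom $\mu_*$ such that, with probability at least $1-L^{-40d^2}$,*
$$\|u-1\|_\infty\le\tfrac12,\qquad|\lambda-\mu_*|\le L^{-2}.\tag{3}$$

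*Proof.* Call a potential *flat* if $\|u-1\|_\infty\le\frac12$. Then $e^{-t(h-\lambda)}(x,y)=u_xP_t(x,y)/u_y$, where the walk is wrapped on the torus and has gap at least $cL^{-2}$. Let $G$ be the inverse of $h-\lambda$ on $u^\perp$. Integrating in $t$, with (2) up to $L^2$ and the gap afterwards, gives $|G_{xy}|\le Cg(x-y)$, where
$$g(x)=\int_0^{L^2}(1+t)^{-d/2}e^{-c|x|/\sqrt{1+t}}\,dt .$$
Note that $g\ge cL^{2-d}$ and $\sum g\le CL^2$. For $d\ge3$, $g(x)\le C(1+|x|)^{2-d}$. The sum $\sum g^2$ is at most $CL^{4-d}$ for $d\le3$, and $C\log L$ for $d=4$.

For two flat potentials, $(h-\lambda)u'=(\lambda'-\lambda+\epsilon'-\epsilon)u'$. We claim that
$$|\lambda'-\lambda|\le CL^{-d}\sum_y|\epsilon'_y-\epsilon_y|,\qquad|u'_x-u_x|\le C\sum_yg(x-y)|\epsilon'_y-\epsilon_y|.\tag{4}$$
The scalar product with $u$ gives the first bound. Applying $G$ gives the second with $u$ replaced by a multiple $bu$. Averaging that bound over $x$ gives $|1-b|\le CL^{2-d}\sum|\epsilon'-\epsilon|$, which is absorbed since $g\ge cL^{2-d}$.

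Fix $s\in[0,D]$. Extend $u_x(s\omega)$ from flat potentials to all $\omega$ by
$$F_x(\omega)=\min_{s\omega'\ \rm flat}\Big[u_x(s\omega')+CD\sum_yg(x-y)|\omega_y-\omega'_y|\Big].$$
By (4) this is an extension, with the indicated Lipschitz weights. By translation symmetry its mean $\bar F$ does not depend on $x$.

McDiarmid's inequality gives $\mathbb P(|F_x-\bar F|>\frac18)\le2e^{-c\Xi}$ with $\Xi=1/(D^2\sum g^2)$. For $d\ge5$ we do better by first averaging $F_x$ over the $\omega_y$ with $|y-x|\le r=cD^{-1/2}$. This changes it by at most $CDr^2\le\frac1{16}$. The remaining variables have $\sum g^2\le Cr^{4-d}$, so we may take $\Xi=D^{-d/2}$.

Suppose $s\omega$ is flat and all $|F_x-\bar F|\le\frac18$. Since $u$ has mean 1, we get $|\bar F-1|\le\frac18$, and so $\|u-1\|_\infty\le\frac14$. Hence, for every $s$,
$$\mathbb P\big(\tfrac14<\|u(s\omega)-1\|_\infty\le\tfrac12\big)\le2L^de^{-c\Xi}.$$

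Now raise $s$ from $0$, where $u=1$. To become non-flat, $u$ must cross this unlikely range continuously. By (4) the crossing takes an $s$-interval of length at least $cL^{-2}$. By Fubini's theorem, $D\omega$ is non-flat with probability at most $CL^{d+2}e^{-c\Xi}$.

Extend $\lambda$ in the same way at $s=D$, and let $\mu_*$ be the mean of the extension. A deviation exceeding $L^{-2}$ has probability at most $2\exp(-cL^{d-4}/D^2)\le2e^{-c\Xi}$. Taking the constant in $L$ small makes $\Xi/\log L$ as large as needed. ∎

Call a site of $\Lambda$ *regular* if the cube of side $L$ around it, wrapped into a torus, satisfies (3). Sites more than $L$ apart are regular independently. For $f$ supported within $L/3$ of a regular site,
$$\langle uf,(h-\lambda)uf\rangle=\sum_{\langle xy\rangle}u_xu_y(f_x-f_y)^2.\tag{5}$$

We also use the localization formula. If $\sum_j\phi_j^2=1$, then $h-\sum_j\phi_jh\phi_j$ has entries $-\frac12\sum_j(\phi_j(x)-\phi_j(y))^2$ on bonds and vanishes elsewhere. With bumps of width $L/4$, it shows that the restriction $h_S$ to a cube of regular sites obeys $h_S\ge\mu_*-C_1L^{-2}$.

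We now show that there is no condensate for $\mu\le\mu_1:=\mu_*-(C_1+1)L^{-2}$. Let $\Delta_S$ be the least energy needed to add or remove a particle in a cube $S$. Every difference $E_S(k+1)-E_S(k)$ of sector energies moves at unit speed under a uniform shift of $\epsilon$. A shift by $2t$ changes the law of the potentials by at most $C|S|t/D$ in total variation. Therefore
$$\mathbb P(\Delta_S\le t)\le C|S|^2t/D .\tag{6}$$
The same bound holds on $\Lambda$. With the Perron–Frobenius theorem it makes ground states almost surely unique.

Put $\sigma_x=a_x+a_x^\dagger$. Heeney, Lis, Ryan and Ueltschi [13, Theorem 2.4(b)] proved the following for arbitrary site potentials. If $x\in S\subset S'$ and $y\in S'\setminus S$, the imaginary-time ordered thermal correlations satisfy
$$\langle\sigma_x\sigma_y(t)\rangle_{S'}\le\sum_{v,v'}\int_0^\beta\langle\sigma_x\sigma_v(s)\rangle_S\,\langle\sigma_{v'}(s)\sigma_y(t)\rangle_{S'}\,ds,$$
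where the sum runs over bonds with $v\in S$, $v'\notin S$. Let $\chi_S(x,y)=2\langle\sigma_x(H_S-E_S)^{-1}\sigma_y\rangle\le2/\Delta_S$ and $\varphi_S(x)=\sum_{v,v'}\chi_S(x,v)$. Letting $\beta\to\infty$ gives
$$\chi_{S'}(x,y)\le\varphi_S(x)\max_{v'}\chi_{S'}(v',y),\qquad\gamma_{xy}\le\varphi_S(x).\tag{7}$$

A multiscale induction in the manner of Ref. [14] now applies. Let $Q_R(x)$ be the cube of radius $R$, and call $x$ *$R$-singular* if $\varphi_{Q_R(x)}(x)>R^{-30d}$. We show that this has probability at most $R^{-8d}$ along the scales $R_0=L^3$, $R\mapsto R'=\lceil R^{3/2}\rceil$.

At the first scale, all sites of the cube are regular except with probability $CL^{3d-40d^2}$. Then $h_S-\mu\ge L^{-2}$, the cube is empty, and $\chi_S=2(h_S-\mu)^{-1}$. The Combes–Thomas estimate gives $\varphi_S(x)\le L^Ce^{-cL}$, as required.

For the step, we may assume two things. Any two $R$-singular sites of $Q_{R'/2}(x)$ lie within $2R$ of each other. Also $\Delta\ge R^{-20d}$ in $Q_{R'}(x)$ and in all its subcubes of radius $3R$. By independence and (6), these fail with probability at most
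$$CR'^{2d}R^{-16d}+CR'^{3d}R^{-20d}/D\le R'^{-8d}.$$
Now iterate (7). At a nonsingular site use $Q_R$ and gain $R^{-30d}$. At a singular site use $Q_{3R}$, lose at most $CR^{21d}$, and land on a nonsingular site. At least $cR^{1/2}$ steps fit inside $Q_{R'/2}(x)$. Hence $\varphi_{Q_{R'}(x)}(x)\le R^C2^{-cR^{1/2}}\le R'^{-30d}$, which closes the induction.

By (7), $\mathbb E\gamma_{xy}\le2R^{-8d}$ for $|x-y|>R$, at every scale. Thus $\rho_0=0$, and $\mu_c\ge\mu_1$.

This insulator is nevertheless doped. Let $CD^{-1/2}\le r\le L/2$, and take a cube of side $r$ with a regular centre. Let $F$ be $u$ times a cutoff equal to 1 on its middle half and 0 near its boundary. By (5), $\langle F,(h-\mu_*)F\rangle\le Cr^{d-2}$.

Fix separated intervals $I_-<I_+$, each of positive probability for $\omega$. With probability $q=C'/(Dr^2)$, redraw each $\omega_x\in I_-$ in the cube from the law conditioned on $I_+$. With probability at least $\frac34$ this lowers $\langle F,hF\rangle$ by $cC'r^{d-2}$. So for large $C'$ the following event has probability at least $\frac12$ under the new law: some $0\le F\le\frac32$ supported inside the cube has
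$$\langle F,(h-\mu_*+r^{-2})F\rangle\le-r^{d-2}.$$
The new law has a density $1+O(q)$ per site relative to the old one. By Cauchy–Schwarz, the event has original probability at least $\frac14e^{-Cq^2r^d}$.

The product state $\bigotimes(\cos\theta_x|0\rangle+\sin\theta_x|1\rangle)$ has energy at most $\langle\theta,(h-\mu)\theta\rangle+C\sum\theta_x^4$. Pack $\Lambda$ with cubes and set $\theta=cF/r$ in those where the event holds. At $\mu=\mu_*-r^{-2}$ each contributes at most $-cr^{d-4}$. Since $H\ge-CN$,
$$\rho(\mu_*-r^{-2})\ge cr^{-4}\exp(-Cr^{d-4}/D^2).\tag{8}$$
For $d\le3$ take $r=cL$, so that $\mu_*-r^{-2}\le\mu_1$. As $\rho$ is nondecreasing, this proves (c).

We turn to the superfluid side. From now on $d\ge4$ and
$$\delta=\mu-\mu_*=\xi^{-2},\qquad\xi_0\le\xi\le L^{1/4},$$
where $\xi_0$ is a large constant. We shall prove $c\delta\le\rho_0\le\rho\le C\delta$.

Let $W$ be the Feynman–Kac measure of $p_t=e^{-t(h-\mu)}$. Call a site *safe* if it lies within $L/4$ of a regular site. Paths from a given site with more than $j\ge Ct$ jumps have total weight at most $e^{-j}$. Paths from a safe site with fewer than $L/12$ jumps have, up to bounded factors, the weights of the walk in (2) for $t\le\xi^2$. So (2) holds for $p_t(x,y)$ when $x$ is safe and $t\le\xi^2$.

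For real $f$ with gradient at most 1, let $\langle\cdot\rangle_f$ refer to the normalized state $\psi_f\propto e^{\sum f_xn_x}\psi$, with density matrix $\gamma^f$. The eigenvalue equation gives
$$\langle H-E\rangle_f=2\sum_{\langle xy\rangle}[\cosh(f_x-f_y)-1]\gamma^f_{xy}\le\sum_{\langle xy\rangle}(f_x-f_y)^2\langle n_x+n_y\rangle_f .\tag{9}$$
The next three lemmas hold for every disorder realization.

**Lemma 2.** *For distinct safe sites, $\langle n_{x_1}\cdots n_{x_k}\rangle\le(C\delta)^k$.*

*Proof.* Let $\theta^i_y=\xi^{2-d}e^{-|y-x_i|/\xi}$ and $\theta=\sum_i\theta^i$, so that $\delta\sum_y\theta_y\le Ck$. We first show
$$\Big\langle\prod_y(1+\theta_y)^{n_y}\Big\rangle\le e^{Ck}.\tag{10}$$
For $0<s\le1$ put $f=\frac12\log(1+s\theta)$, $\vartheta=s\theta/(1+s\theta)$ and $m=\sum\vartheta_y\langle n_y\rangle_f$. Since $m=s\,\partial_s\log\langle\prod(1+s\theta_y)^{n_y}\rangle$, it suffices to prove $m\le Csk$.

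By (9), $\langle H-E\rangle_f\le C\delta m$. Apply amplitude damping, which removes a particle at $y$ with probability $\vartheta_y$. The new density matrix is $\sqrt{1-\vartheta}\,\gamma^f\sqrt{1-\vartheta}$, and the new energy is at least $E$. Let $\phi_z$ be the translates of a bump of width $\xi$, with $\sum_z\phi_z^2=1$, and put $F_z=\phi_z\sqrt\vartheta$. The localization formula for the family $\{\sqrt{1-\vartheta},F_z\}$ gives
$$\sum_z{\rm tr}\,[F_z(h-\mu)F_z\gamma^f]\le C\delta m .\tag{11}$$

Now use the hard core. We have $\gamma^f=\sum_Z|\psi_Z\rangle\langle\psi_Z|$, where $\psi_Z(y)=\psi_f(Z\cup y)$ off $Z$ and $\psi_Z=0$ on $Z$. Tile $\Lambda$ by boxes $b$ with sides between $r$ and $2r$, where $r^{-d}$ is a large constant times $\delta$. In $d\ge3$ the effective resistance between any two sites of a box is bounded. So if $Z$ meets $b$, the Dirichlet sum of $\psi_Z/u$ over $b$ is at least $cr^{-d}\sum_b\psi_Z^2$. Summing over $Z$ gives at least $cr^{-d}(\langle N_b\rangle_f-1)$.

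Insert this into (11), using (5) for all $z$ within $L/20$ of some $x_i$. The gradients of $F_z$ cost another $C\delta m$. The remaining terms involve only sites on which $\vartheta$ has total mass at most $ske^{-\xi}$. Thus
$$cr^{-d}m\le C\delta m+Cr^{-2d}\sum_y\vartheta_y+Cske^{-\xi}.$$
Our choice of $r$ gives $m\le Csk$, which proves (10).

Finally, write $\psi=e^{-\xi^2(H-E)}\psi$ in paths, and drop the exclusion constraints on the paths ending at $x_1,\dots,x_k$. Since $e^{-t(H-E)}$ is a contraction in every sector,
$$\|a_{x_1}\cdots a_{x_k}\psi\|\le\sum_{y_1,\dots,y_k}\prod_ip_{\xi^2}(x_i,y_i)\,\|a_{y_1}\cdots a_{y_k}\psi\|.$$
Here $p_{\xi^2}(x_i,y)\le C\delta\theta^i_y$. By Cauchy–Schwarz the square of the right side is at most $(C\delta)^k\sum\langle\prod_i\theta^i_{y_i}n_{y_i}\rangle$, summed over distinct $y_i$. Each term of this sum occurs in the expansion of (10). ∎

In particular $\rho\le C\delta+L^{-40d^2}\le C\delta$.

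Pack $\Lambda$ with a cubic array of *blocks* of side $\ell=\lceil A\xi\rceil$, with $A$ a large constant. A block is regular if its centre is. Put $\mathcal N=\delta\ell^d$, which tends to infinity with $\xi$.

**Lemma 3.** *For some $c_0>0$, any $k$ regular blocks all contain fewer than $c_0\mathcal N$ particles with probability at most $e^{-c\mathcal Nk}$.*

*Proof.* In each of the blocks let $\phi$ be the square of a piecewise linear cutoff, equal to 1 on the middle half and 0 on the boundary. For $0\le s\le1$ put $f=-s\phi/2$ and $m=\sum\phi_x\langle n_x\rangle_f$. By (9), $\langle H-E\rangle_f\le C\delta m+Ck\ell^{d-5}$, the last term coming from boundary sites.

Apply the local rotations
$$a_x\to a_x\cos^2\theta_x+e^{i\varphi}(1-2n_x)\cos\theta_x\sin\theta_x-e^{2i\varphi}a_x^\dagger\sin^2\theta_x$$
and average over $\varphi$. Take $\theta$ equal to $c\sqrt\delta\,u$ times a cutoff supported in the middle quarter of each block. By (5), for large $A$ the energy changes by at most
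$$\langle\theta,(h-\mu)\theta\rangle+C\sum\theta_x^4+C\delta m\le-c\delta\mathcal Nk+C\delta m .$$
The energy cannot fall below $E$, so $m\ge c\mathcal Nk$. Integrating in $s$ gives $\langle e^{-\sum\phi_xn_x}\rangle\le e^{-c\mathcal Nk}$. Markov's inequality finishes the proof. ∎

We now pass to world lines. Put $T=\tau\xi^2$, with $\tau$ small. Constants without subscripts will not depend on $\tau$ or on the parameters $K,K_0,K_1$ below, until these are fixed.

Expanding $1=\langle\psi,e^{-2T(H-E)}\psi\rangle$ gives a probability law on sets of paths $w:[-T,T]\to\Lambda$. No two paths *meet*, that is, occupy one site at one time. Each time slice $X_t$ has law $\psi^2$. Given the endpoints $(\alpha,\beta)$ of every path, the paths are independent $W$-bridges conditioned not to meet.

If we single out $k$ paths and drop their constraints, the others sum to $\langle\prod a_{\alpha_i}\psi,e^{-2T(H-E)}\prod a_{\beta_i}\psi\rangle$. Lemma 2 then gives, for $F\ge0$,
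$$\mathbb E\sum_{\rm distinct}F(w_1,\dots,w_k)\le\int F\,dI^{\otimes k},\qquad I=\zeta_\alpha\zeta_\beta W.\tag{12}$$
Here $\zeta^2=C\delta$ on safe sites and $\zeta=1$ elsewhere. In particular, the number $n$ of paths in a set $\mathcal P$ obeys $\mathbb E2^n\le e^{I(\mathcal P)}$.

Our aim is to expose independent coin tosses inside this law. Call a path *tame* if it stays within $A_1\ell$ of its start and makes at most $A_1T$ jumps. Call it *eligible* if it is tame, starts in a regular block $B$, and ends within $\ell$ of its start. A *link* is a pair of blocks at array distance 1 or 2.

Take eligible endpoints and a site $v$ in $B$ or in a block linked to $B$. Let $\nu_{\alpha v\beta}$ be the normalized restriction of $W$ to tame paths with $w(-T)=\alpha$, $w(0)=v$, $w(T)=\beta$. Fix $A_1$ large, independently of $\tau$. Applying (2) at the exit time shows that these paths have weight at least $\frac14p_T(\alpha,v)p_T(v,\beta)\ge c_\tau\ell^{-2d}$, once $\xi$ is large.

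For a link $e\ni B$, let $\nu_e$ be the average of $\nu_{\alpha v\beta}$ over $v$ in its two blocks. Since $p_{2T}\le C_\tau\ell^{-d}$, the bridge law $b$ satisfies $\sum_e\nu_e\le C_\tau b$. Put $\kappa=K/\mathcal N$. We add three kinds of auxiliary randomness.

1. Each eligible path is independently marked *active on $e$* with probability $\kappa\,d\nu_e/db$, for at most one $e$. Its total marking probability is at most $C_\tau\kappa<1$. The bound (12) extends to marked paths, and the active paths starting in one block have $I$-mass at most $CK$.
2. Each block $B$ receives $m_B$ *slots*, where $m_B$ counts the active paths whose link contains $B$. The active paths lying in $B$ at time 0 take uniformly random distinct slots and give them their positions. The other slots get independent uniform positions in $B$.
3. For each active path, and each other slot $v$ in the two blocks of its link, we draw a path from $\nu_{\alpha v\beta}$. These draws and the path itself are its *candidates*.

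An active path is *free* if none of its candidates meets an inactive path, or a candidate of another path for a different slot. Let $\mathcal F$ record the endpoints, marks, inactive paths, slot positions and candidates, and the slots taken by the paths that are not free.

*Given $\mathcal F$, the free paths choose between their two blocks by independent fair coins, and then take uniformly random distinct slots among those left.*

To see this, note that before we condition on no meetings, slot positions and candidates are independent of these choices. The conditioning does not restrict the choices of free paths. If $j$ non-free and $n$ free paths lie in $B$, each assignment has weight $1/(m_B)_{j+n}$, in falling factorials. The free paths have $(m_B-j)_n$ assignments. The product $1/(m_B)_j$ does not depend on $n$, which proves the statement.

Call a block *good* if it is regular, at most $K_1$ active paths start within $5A_1\ell$ of it, and each of its links carries at least $K_0$ free paths. Otherwise call it *bad*.

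**Lemma 4.** *Given $K_0$ and $\eta>0$, one can choose $K,K_1,\tau,\xi_0$, in this order, so that any $k$ regular blocks are all bad with probability at most $\eta^k$.*

*Proof.* A bad regular block has one of the five defects listed below. By passing to a fixed fraction of the blocks, it suffices to treat one defect occurring on $k$ blocks more than $20A_1\ell$ apart. We must bound its probability by $\eta'^k$, with $\eta'$ arbitrarily small.

We need a hitting estimate. Fix one tame path starting in each of the $k$ blocks. For a subset $S$ of these, let $I_S$ be the $I$-mass of paths meeting all its members. A first meeting with a tame path occurs at time $-T$, at one of its jumps, or by a jump onto it. These possibilities have total measure at most $CT$. By (2), the pieces before the first and after the last such meeting each contribute $C\sqrt\delta$. A piece joining two of them at distance $r$ contributes $C\xi^{-d}e^{-r/\xi}$. Hence $\sum_{|S|=j}I_S\le Ck\tau(CT\xi^{-d})^{j-1}$, and
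$$\sum_{\rm partitions}\prod_SI_S\le\tau^k\exp\Big(\sum_S\tau^{-|S|}I_S\Big)\le(C\tau)^k.\tag{13}$$

(i) *Fewer than $c_0\mathcal N/2$ eligible paths start in the block.* Either it holds fewer than $c_0\mathcal N$ particles, or more than $c_0\mathcal N/2$ ineligible paths start there. Lemma 3 handles the first case. By (2), ineligible paths have $I$-mass an arbitrarily small fraction of $\mathcal N$ per block, for small $\tau$ and large $\xi$. So (12) bounds the second case by $e^{-c\mathcal Nk}$.

(ii) *More than $K_1$ active paths start within $5A_1\ell$.* By (12) the probability is at most $(2^{-K_1}e^{CK})^k$. In the remaining cases we assume that (i) and (ii) do not occur.

(iii) *A candidate of an active path from the block meets an inactive path.* That candidate is the active path itself, a draw for a slot held by a second active path, or a draw for one of at most $2K_1$ empty slots. Apply (12) to these active paths together with the inactive paths that hit the candidates. Integrate over the latter by (13). The bound is $[CK(1+CK+2K_1)\tau]^k$.

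(iv) *Such a candidate meets a candidate of another path for a different slot.* Apply (12) to the two active paths and to the holders, if any, of the two slots. Under $I$, the time-0 position of a path active on a given link is uniform and independent of its endpoints. So the four endpoints and two slot positions have joint weight at most $C_{\tau,K,K_1}\ell^{-6d}$. Given these, the two candidates are independent, with laws at most $C_\tau\ell^{2d}W$. The first ranges over $W$-mass $C\ell^d$, and the paths meeting it have $W$-mass at most $CT$. The bound is $(C_{\tau,K,K_1}T\ell^{-d})^k$, which is small for large $\xi$.

(v) *On some link $e$, fewer than $K_0$ active paths start in the block.* Fix these links, at a cost $C^k$. In each block pick uniformly one of the at least $c_0\mathcal N/4$ eligible inactive paths. Propose a replacement for it drawn from $\nu_e$. Again we may treat separately the case where every proposal meets another path and the case where none does.

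The first case has probability at most $(C\tau)^k$, by (12) and (13). In the second, make all the replacements and mark them active. The result is an allowed configuration with at most $K_0$ such active paths per block. Integrating out a discarded path gives a factor at most 1, while a new path carries weight $\kappa\nu_e$ in the marked law. So this case has probability at most $(4K_0/c_0\mathcal N\kappa)^k=(4K_0/c_0K)^k$.

All these bounds become small in the stated order of choices. ∎

Next we need many routes through good blocks. Benjamini, Pemantle and Peres [15, Theorem 1.1 and Lemma 3.1] give a random sequence $Y_t\in\mathbb Z^2$, with $Y_0=0$ and steps of size at most 1, with the following property. For two independent copies, the number $\mathcal I$ of times with $Y_t=Y'_t$ has an exponential tail. Fix $K_0$ so that $\mathbb E(1+1/K_0)^{2\mathcal I}\le2$.

Take blocks $B$ and $B'=B+z$ with $z_1=|z|=n$, both at array distance at least $3n$ from the edge of the array. Such pairs form a positive fraction of all pairs. For each $Y$ consider the sheet of blocks
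$$(t,s)\mapsto B+\lfloor tz/n\rfloor+(0,Y_{\min(t,n-t)},s,0,\dots,0),\qquad0\le t,s\le n .$$
We use the fourth coordinate $s$ to step around bad blocks, as in Lipschitz percolation [16].

A *climb* starts at height $s=0$. It may step from a bad $(t,s)$ to $(t,s+1)$, or from any $(t,s)$ with $s\ge1$ to $(t\pm1,s-1)$. Let $s_t$ be the greatest height reached above $t$. Then $|s_{t+1}-s_t|\le1$. If $s_0=s_n=0$, the blocks $(t,s_t)$ are good and form a route of links from $B$ to $B'$. The routes for $Y$ and $Y'$ share at most $2\mathcal I$ links, whatever their heights.

If $s_0>0$, some self-avoiding climb of $j\ge1$ steps ends above $t=0$ and visits more than $j/2$ bad blocks. There are two cases.

- At least $j/4$ of them are regular. By Lemma 4 this has probability at most $\sum_jj6^j\eta^{j/4}$.
- At least $j/4$ are irregular. Then the climb visits $k\ge cj/L^d$ irregular centres more than $L$ apart. Their successive array distances, starting from $B$, sum to at most $CL^dk$. There are at most $(CL^{d^2})^k$ such sequences, so the probability is at most $\sum_{k\ge1}(CL^{-39d^2})^k$.

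The same holds for $s_n$. Fix $\eta$ so small that each $Y$ yields a route with probability at least $\frac78$, jointly over disorder and world lines. This fixes all parameters. By Markov's inequality, with probability at least $\frac34$ the successful $Y$ have measure at least $\frac12$. This event is determined by the disorder and $\mathcal F$, and we work on it.

Choose a successful $Y$ at random, and pick a uniformly random free path on each link of its route. Let $Q$ be the law of the coins when each picked path is forced to the end of its link nearer $B$. Let $Q'$ force each to the other end. Relative to fair coins, both densities have second moment
$$\mathbb E\,2^{\#\text{common picks}}\le4\,\mathbb E(1+1/K_0)^{2\mathcal I}\le8,$$
where the expectation is over two independent choices.

Let $\mathbf n$ list the numbers of free paths in the blocks, and let $\mathbf n'$ be $\mathbf n$ with one unit moved from $B$ to $B'$. Passing from $Q$ to $Q'$ changes $\mathbf n$ to $\mathbf n'$, since every intermediate block gains one path and loses one. Let $\pi$ and $q$ be the laws of $\mathbf n$ under fair coins and under $Q$. Then $\sum q(\mathbf n)^2/\pi(\mathbf n)\le8$ and $\sum q(\mathbf n)^2/\pi(\mathbf n')\le8$. Hölder's inequality applied to $\sum q=1$ gives
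$$\sum_{\mathbf n}\sqrt{\pi(\mathbf n)\pi(\mathbf n')}\ge\tfrac18 .$$

Given $\mathbf n$, the occupied slots are uniform subsets of those available. By the definition of a free path, the slots open to it have distinct positions. The number of inclusions between subsets of two consecutive sizes is at least the geometric mean of the numbers of such subsets. Hence
$$\sum_{x\in B,\,y\in B'}\sum_Z\sqrt{\mathbb P(X_0=Z\cup x,\ \mathcal E_{xy}\mid\mathcal F)\;\mathbb P(X_0=Z\cup y,\ \mathcal E_{yx}\mid\mathcal F)}\ \ge\ \tfrac18 .\tag{14}$$
Here $Z$ contains neither $x$ nor $y$. The event $\mathcal E_{xy}$ says that the path at $x$ is active, and that $y$ is an empty slot of a block with at most $K_1$ slots.

Given the unmarked world lines, $\mathcal E_{xy}$ has probability at most $C\kappa\ell^{-d}$. By Cauchy–Schwarz, the average over $\mathcal F$ of a term of (14) is therefore at most $C\kappa\ell^{-d}\psi(Z\cup x)\psi(Z\cup y)$. The sum of these products over $Z$ is $\gamma_{xy}$. Averaging over the disorder as well,
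$$\sum_{x\in B,\,y\in B'}\mathbb E\gamma_{xy}\ge c\,\ell^d/\kappa\ge c\,\delta\,\ell^{2d}.$$
This holds for a positive fraction of block pairs, uniformly in $M$, and all $\gamma_{xy}$ are nonnegative. Thus $\rho_0\ge c\delta$.

The theorem follows. We have shown $\mu_*-CL^{-2}\le\mu_c\le\mu_*+L^{-1/2}$, and $c\delta\le\rho_0\le\rho\le C\delta$ for $L^{-1/2}\le\delta\le\xi_0^{-2}$. Since $\log L$ is of order $\Gamma$, this is (a). Monotonicity of $\rho$ gives $\rho_c\le CL^{-1/2}$, and (8) with $r=CD^{-1/2}$ gives the lower bound in (b). ∎

The scope of the result should be kept in mind. The glass is nearly empty, but it is present, in agreement with Ref. [3], and it occupies an interval of width of order $D$ in $\mu$. We treat hard-core bosons, and so say nothing about the tips of soft-core lobes. Superfluidity here means off-diagonal long-range order. In $d=4$ the two exponents in (b) do not match, and in $d=2,3$ we only bound $\rho_c$ from below. The critical behaviour inside the exponentially narrow window remains open.

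To conclude, the dimension four singled out in Ref. [2] marks a real change in the exact ground state. Below it, the Bose glass holds a density at least algebraic in the disorder. From four dimensions on, an exponentially small doping produces a condensate, whose amplitude then grows as $(\mu-\mu_c)^{1/2}$. For $d\ge5$, $\log(1/\rho_c)$ is of exact order $(J/D)^{d/2}$.

---

[1] M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).

[2] F. Pázmándi and G. T. Zimányi, *Direct Mott insulator-to-superfluid transition in the presence of disorder*, Phys. Rev. B **57**, 5044 (1998).

[3] L. Pollet, N. V. Prokof'ev, B. V. Svistunov and M. Troyer, arXiv:0903.3867; V. Gurarie *et al.*, arXiv:0909.4593.

[4] G. M. Falco, T. Nattermann and V. L. Pokrovsky, Phys. Rev. B **80**, 104515 (2009).

[5] S. V. Syzranov, V. Gurarie and L. Radzihovsky, Phys. Rev. B **91**, 035133 (2015).

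[6] F. Klopp, Commun. Math. Phys. **232**, 125 (2002); A. Elgart, arXiv:0804.3347.

[7] T. C. Dorlas, L. A. Pastur and V. A. Zagrebnov, J. Stat. Phys. **124**, 1137 (2006); C. Boccato, J. Kerner, M. Pechmann and W. Spitzer, arXiv:2606.30277.

[8] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.

[9] Y. Peres and A. Sly, arXiv:1409.4490.

[10] C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).

[11] T. Delmotte, Rev. Mat. Iberoamericana **15**, 181 (1999).

[12] C. McDiarmid, in *Surveys in Combinatorics* (Cambridge University Press, 1989), p. 148.

[13] L. Heeney, M. Lis, K. Ryan and D. Ueltschi, arXiv:2612.37706.

[14] H. von Dreifus and A. Klein, Commun. Math. Phys. **124**, 285 (1989).

[15] I. Benjamini, R. Pemantle and Y. Peres, *Unpredictable paths and percolation*, arXiv:math/9701227.

[16] N. Dirr, P. W. Dondl, G. R. Grimmett, A. E. Holroyd and M. Scheutzow, Electron. Commun. Probab. **15**, 14 (2010).
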